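\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,a4wide}

\def\C{\mathbf{C}}
\def\R{\mathbf{R}}
\def\N{\mathbf{N}}
\def\P{\mathbf{P}}
\def\e{\varepsilon}
\def\la{\lambda}
\def\htop{h_{\rm top}}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{exa}[lem]{Example}

\begin{document}

\title{Entropy of rational mappings with equal dynamical degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study rational self-maps of a complex projective manifold of dimension $k$ whose
dynamical degrees satisfy $\la_{k-2}<\la_{k-1}=\la_k$. These maps are not cohomologically
hyperbolic, and their entropy can be smaller than $\log\la_k$. We isolate two algebraic
obstructions and prove that, in their absence, every nonempty Zariski open set contains
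compact invariant sets with entropy arbitrarily close to $\log\la_k$. No stability, energy
or Diophantine condition is needed.

In particular, a surface map with $\la_1=\la_2>1$ has entropy $\log\la_2$ as soon as it has
no invariant fibration and no periodic point of indeterminacy. This answers the question of
Kaschner, P\'erez and Roeder on the entropy of their examples.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a complex projective manifold of dimension $k\geq2$, let $H$ be a very ample
divisor, and let $f:X\dashrightarrow X$ be a dominant rational map. We set
$$
\deg_p(f)=f^*H^p\cdot H^{k-p}\quad\text{and}\quad \la_p=\lim_{n\to\infty}\deg_p(f^n)^{1/n}.
$$
The dynamical degrees $\la_p$ are birational invariants and form a log-concave sequence.
The last one, $\la_k$, is the topological degree. The topological entropy is defined by
counting separated orbits that avoid the indeterminacy set $I$, and Dinh and Sibony
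\cite{ds1} proved that
\begin{equation}\label{eq:upper}
\htop(f)\leq\log\max_p\la_p .
\end{equation}
Equality can fail: Guedj \cite{g1} observed that $(z,w)\mapsto(z^d,w+1)$ has zero entropy on
$\P^2$. Friedland \cite{fr} conjectured that equality holds after a birational change of model.

Nearly all known lower bounds assume that one dynamical degree exceeds the others. When
$\la_k>\la_{k-1}$, equality in \eqref{eq:upper} is a theorem of Guedj \cite{g2} (see also
\cite{dnt}). For surface maps with $\la_1>\la_2$, it was obtained by Diller, Dujardin and
Guedj \cite{ddg2,ddg3} under a stability assumption and a finite energy condition. In this
article we consider the borderline case
\begin{equation}\label{eq:equal}
\la_{k-2}<\la_{k-1}=\la_k=:\la .
\end{equation}
For surfaces this reads $\la_1=\la_2>1$, which is the case left between the two theories
just mentioned. Kaschner, P\'erez and Roeder \cite{kpr} showed that such maps need not
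preserve a fibration, and asked whether their two examples have entropy $\log\la$. Diller,
Liu and Roeder \cite{dlr} constructed open sets of examples with uniformly hyperbolic
measures of entropy $\log\la$, and noted that little besides \eqref{eq:upper} was known
in general.

\medskip
\begin{center}$\diamond$\end{center}
\medskip

We will show that only two phenomena, both algebraic, can lower the entropy. The first is a
\emph{wandering hypersurface}. By this we mean an irreducible hypersurface $W$ whose strict
images $f^n(W)$ are pairwise distinct hypersurfaces, and such that $f^n|_W$ has the full degree
$\la^n$ for every $n$.

The second needs some vocabulary. A Zariski open set $U$ is \emph{regular} if $f$ restricts to
a finite \'etale map of degree $\la$ from an open subset of $X$ onto $U$. All small enough
Zariski open sets are regular. A \emph{backward orbit in $U$} of length $n$ is a sequence
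$x_0,\dots,x_n$ in $U$ in which $x_j$ is one of the $\la$ preimages of $x_{j-1}$. A
\emph{valued field} will always be a complete, algebraically closed, non-Archimedean field
$K\supset\C$ whose absolute value is trivial on $\C$. The \emph{depth} of $x\in U(K)$ is
$\delta(x)=-\log{\rm dist}(x,X\setminus U)$. For instance, the depth of a formal arc is its
order of contact with $X\setminus U$. A point $x\in U(K)$, with $U$ regular, is a \emph{trap} if
\begin{itemize}
\item[-] it has $\la^{n-o(n)}$ backward orbits of length $n$ in $U(K)$, and
\item[-] the depth is bounded below by one positive constant on all its backward orbits in $U(K)$.
\end{itemize}
Our main result is the following.

\begin{theo}\label{theo:main}
Assume that $f$ satisfies \eqref{eq:equal}, and has no wandering hypersurface and no trap.
Then for every $\e>0$, every nonempty Zariski open subset of $X\setminus I$ contains a compact
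invariant set on which $f$ has entropy at least $\log\la-\e$.

In particular $\htop(f)=\log\la$ on every smooth projective birational model.
\end{theo}

Each of the two obstructions occurs in examples where the conclusion fails (see
\S\ref{subs:obstructions}). Note that no assumption is made on the rate at which orbits
approach the indeterminacy set, in contrast with the energy conditions of \cite{ddg2}.

On surfaces there is a simple criterion. We say that $p\in I$ is \emph{periodic} if there are
points $p=p_0,p_1,\dots,p_m=p$, with $m\geq1$, such that each pair $(p_j,p_{j+1})$ lies in the
closure of the graph of $f$. Fibrations are allowed to have base points.

\begin{theo}\label{theo:surface}
Let $X$ be a surface and assume that $\la_1=\la_2=\la>1$. If $f$ preserves no fibration and
has no periodic point of indeterminacy, then $\htop(f)=\log\la$. More precisely,
\begin{itemize}
\item[-] either the conclusion of Theorem \ref{theo:main} holds,
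\item[-] or there is an irreducible curve $E$, of some period $m$, on which $f^m$ has degree $\la^m$.
\end{itemize}
\end{theo}

This answers the entropy question of \cite{kpr}. It also extends the entropy formula of
\cite{dlr} from a Euclidean open set of parameters to very general ones.

\begin{theo}\label{theo:examples}
\begin{enumerate}
\item The two maps of Kaschner, P\'erez and Roeder have entropy $\log 2$ on $\P^2$.
\item Let $f:\P^2\dashrightarrow\P^2$ have algebraic and topological degrees both equal to
$d\geq2$. Then $\htop(T\circ f)=\log d$ for all $T\in{\rm Aut}(\P^2)$ outside a countable
union of proper algebraic subsets.
\end{enumerate}
\end{theo}

These results stop short of a complete classification. We do not know whether a surface map
with a trap but no invariant fibration can have entropy less than $\log\la$, and we do not
construct a measure of maximal entropy.

\medskip

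Here is the idea of the proof. When $\la_k>\la_{k-1}$, a convergent series of potentials keeps
most preimages of a point away from the critical set. Under \eqref{eq:equal} this series need
not converge, so we select preimages instead. Whether or not there are traps, we show that
$\la^Ne^{-\e N}$ backward orbits of length $N$ multiply the depth by at most $e^{O(\e N)}$. If
there is no trap, then $O(\e N)$ further steps, suitably chosen, bring the depth back down.
The first assertion is the difficult one, because a point can be extremely close to the
images of the critical set, whose degrees grow exponentially. It rests on the fact that,
seen from a given point, hypersurfaces of all degrees can cluster at no more than $k$ widely
separated scales (Theorem \ref{thm:scales}).

Several of the tools are borrowed. Counting inverse branches on a disc follows Briend and Duval
\cite{bd}. The passage to non-Archimedean limits along an ultrafilter is used in dynamics by Luo
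\cite{luo} and by Favre and Gong \cite{fg}. The Noetherian argument of \S\ref{subs:zariski} is
in the spirit of work on exceptional sets by Dinh and Sibony \cite{ds2} and Gignac \cite{gi}.
Theorem \ref{thm:scales} combines Demailly's approximation by multiplier ideals \cite{de,del}
with a dimension count of the kind used in transcendence theory (compare \cite{ph}).

\medskip
\begin{center}$\diamond$\end{center}
\medskip

Theorem \ref{thm:scales} is proved in \S\ref{sec:scales}. In \S\ref{sec:backward} we draw the
consequences of the absence of the two obstructions. Theorem \ref{theo:main} is proved in
\S\ref{sec:entropy}, and Theorem \ref{theo:surface} in \S\ref{sec:surfaces}. The examples,
including Theorem \ref{theo:examples}, are in \S\ref{sec:examples}.

\section{Clusters of zeros near a point}\label{sec:scales}

This section concerns only polynomials, and the map $f$ plays no role in it.

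\subsection{Gauss valuations}\label{subs:gauss}
Let $K$ be a valued field, set $v=-\log|\cdot|$, and fix $y\in K^k$ with all $|y_j|\leq1$.
For $s\geq0$ and nonzero $P\in\C[z_1,\dots,z_k]$, we put
$$
v_s(P)=\min_{\alpha\in\N^k}\big(v(\partial^\alpha P(y))+|\alpha|s\big).
$$
This is the Gauss valuation of the polydisc with center $y$ and radius $e^{-s}$. It extends to
a valuation of $\C(z_1,\dots,z_k)$, and
\begin{equation}\label{eq:gauss}
0\leq v_s(P)\leq s\deg P,\qquad v_s(\partial h/\partial z_j)\geq v_s(h)-s
\end{equation}
for nonzero polynomials $P$ and rational functions $h$.

The function $s\mapsto v_s(P)$ is concave and piecewise affine. For $0<a\leq b$, let $n_P(a,b)$
be its left derivative at $a$ minus its right derivative at $b$. Suppose that $u\in\C^k$ lies
outside a suitable proper algebraic subset, depending on $P$ and $y$. Then each homogeneous part
of the Taylor expansion of $P$ at $y$ attains its Gauss norm at $u$. Hence $v_s(P)$ is also the
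Gauss valuation of $t\mapsto P(y+tu)$ on the disc $|t|\leq e^{-s}$, and $n_P(a,b)$ is the number
of roots $t$ with $a\leq v(t)\leq b$, counted with multiplicity.

\begin{thm}\label{thm:scales}
Let $A=1+k(k+4)$. If $\eta>0$ is small enough in terms of $k$, then for every $K$ and $y$ there
exists $a\in[\eta^{-1},\eta^{-A}]$ such that
$$
n_P(a,a\eta^{-2})\leq\eta\deg P\quad\text{for all nonzero }P\in\C[z_1,\dots,z_k].
$$
\end{thm}

The polynomial bound on $a$ is essential for us. The pigeonhole principle would only give a
bound that is exponential in $1/\eta$, even for a single $P$.

\subsection{Proof of Theorem \ref{thm:scales}}
We first replace $P$ by polynomials of small degree.

\begin{lem}\label{lem:approx}
Let $P$ have degree $d\geq1$, and let $c\geq1$ be an integer. There are finitely many nonzero
complex polynomials $G_l$ of degree at most $c$ such that, for all $s\geq0$,
$$
\frac cd\,v_s(P)-ks\leq\min_l v_s(G_l)\leq\frac cd\,v_s(P).
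$$
\end{lem}

\begin{proof}
Let $D$ be $c/d$ times the divisor of degree $d$ defined by $P$ on $\P^k$, and let $\mathcal J$
be its multiplier ideal. Nadel vanishing gives $H^i(\P^k,\mathcal J(c-i))=0$ for $i\geq 1$. So
$\mathcal J(c)$ is globally generated \cite[\S9.4]{la}, and we let the $G_l$ be the
dehomogenized generators. The subadditivity theorem \cite{del} states that the multiplier ideal
of $dD$ is contained in $\mathcal J^d$. Thus $P^c\in\mathcal J^d$ on $\C^k$, which gives the
upper bound.

For the lower bound, take a log resolution of $P$. The valuation $v_s$ has a center on it.
Choose local coordinates $\zeta_i$, at a closed point of the closure of this center, in which $P$
and the Jacobian of the resolution are units times $\prod\zeta_i^{p_i}$ and $\prod\zeta_i^{k_i}$
respectively. By the definition of $\mathcal J$,
$$
v_s(G_l)\geq\sum_i\big(\lfloor cp_i/d\rfloor-k_i\big)v_s(\zeta_i)
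\geq\frac cd\,v_s(P)-\sum_i(1+k_i)v_s(\zeta_i).
$$
The determinant of the matrix $(\zeta_i^{-1}\partial\zeta_i/\partial z_j)$ is a unit times
$\prod\zeta_i^{-1-k_i}$, and all entries have valuation at least $-s$ by \eqref{eq:gauss}.
Therefore the last sum is at most $ks$.
\end{proof}

\begin{lem}\label{lem:break}
Assume that $n_P(a,b)>\eta\deg P$, and let $c\geq3k/\eta$ be an integer. Then there are complex
polynomials $Q,Q'$ of degree at most $c$, not vanishing at $y$, such that
$$
a/2\leq v\big(Q(y)/Q'(y)\big)\leq2cb .
$$
\end{lem}

\begin{proof}
Set $\Phi(s)=v_s(P)/\deg P$ and $\Psi(s)=\min_l v_s(G_l)/c$, so that
$\Phi(s)-ks/c\leq\Psi(s)\leq\Phi(s)$. Since $\Phi$ is concave, the mean slope of $\Psi$ is at
least $\Phi'(a^-)-2k/c$ on $[a/2,a]$, and at most $\Phi'(b^+)+k/c$ on $[b,2b]$. The first number
exceeds the second, so $\Psi$ has a corner at some $s\in[a/2,2b]$.

Now $c\Psi$ is the minimum of finitely many functions $v(Q(y))+js$, where $Q$ is a derivative of
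some $G_l$ and $j\in\{0,\dots,c\}$. At the corner, two of them with different slopes agree.
This gives $v(Q(y)/Q'(y))=(j'-j)s$ with $1\leq j'-j\leq c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scales}]
Set
$$
c=\lceil3k/\eta\rceil,\qquad\tau=((k+1)c)^k+1,\qquad B=4c\tau\eta^{-2},\qquad
a_i=B^i/\eta\quad(0\leq i\leq k).
$$
For small $\eta$ we have $B\leq\eta^{-k-4}$, so all $a_i$ lie in $[\eta^{-1},\eta^{-A}]$. Assume
that none of them has the required property. Lemma \ref{lem:break} then gives $Q_i,Q_i'$ such
that the numbers $\rho_i=v(Q_i(y)/Q_i'(y))$ are positive and satisfy $\rho_{i+1}\geq\tau\rho_i$.
The sums $\sum n_i\rho_i$, with integers $0\leq n_i<\tau$, are therefore pairwise distinct. So
the $\tau^{k+1}$ polynomials
$$
\prod_{i=0}^kQ_i^{\,n_i}\,(Q_i')^{\tau-1-n_i}
$$
take values at $y$ with pairwise distinct valuations. As $v$ is trivial on $\C$, they are
linearly independent over $\C$. Their degrees are less than $(k+1)c\tau$, whence
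$\tau^{k+1}\leq((k+1)c\tau)^k$. This contradicts the choice of $\tau$.
\end{proof}

\section{Backward orbits}\label{sec:backward}

From now on $f$ satisfies \eqref{eq:equal}. Fix a finite morphism $\pi:X\to\P^k$ with
$\pi^*\mathcal O(1)=H$. Inside any given nonempty Zariski open set, we choose a regular open set
$V=\pi^{-1}(V_0)$, where $V_0$ is the complement of a hypersurface and $\pi$ is \'etale over
$V_0$. We write $f:V'\to V$ for the finite \'etale map of degree $\la$. Both $V$ and $V'$ are
affine open subsets of $X$.

\subsection{The choice of an open set}\label{subs:zariski}
Here points are scheme points, and the dimension and degree of a point are those of its closure.
Let $U\subset V$ be open and let $\xi\in U$. The points on the backward orbits of $\xi$ in $U$,
including $\xi$ itself, are its \emph{descendants}. Let $N_n(\xi)$ be the number of backward
orbits in $U$ of length $n$ that start from a geometric point over $\xi$. This is the
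cardinality of a fiber of a separated \'etale map, so $N_n$ is lower semicontinuous.

If $\zeta$ is a descendant of $\xi$ of order $n$ and dimension $d$, we denote by $[\zeta:\xi]$
the degree of $f^n$ on its closure. Then
\begin{equation}\label{eq:bezout}
[\zeta:\xi]\,\deg\xi\leq\deg\zeta\cdot\deg_d(f^n).
\end{equation}
Indeed, the left side counts isolated intersection points of $\overline\zeta$ with the preimage
of a general linear section of codimension $d$, so B\'ezout's inequality applies.

\begin{lem}\label{lem:greedy}
Let $\theta\geq1$. Assume that for every descendant $\zeta$ of $\xi$ there is $j\in\{1,\dots,L\}$
with $N_j(\zeta)\geq\theta^j$. Then $N_n(\xi)\geq\theta^{n-L}$ for all $n$.
\end{lem}

\begin{proof}
Backward orbits can always be continued, so $N_n(\xi)\geq1$. This settles $n\leq L$. For $n>L$,
use induction and the identity $N_n(\xi)=\sum[\zeta:\xi]N_{n-j}(\zeta)$, where the sum is over
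the descendants of order $j$.
\end{proof}

\begin{pro}\label{pro:open}
Assume that $f$ has no wandering hypersurface. There is a nonempty open set $U\subset V$ such that
\begin{enumerate}
\item for every $\theta\in[1,\la)$ there is $L$ with $N_n(\xi)\geq\theta^{n-L}$ for all
$\xi\in U$ and all $n$;
\item every point of codimension one in $U$ has a descendant $\zeta$ with $N_n(\zeta)=\la^n$ for
all $n$.
\end{enumerate}
\end{pro}

\begin{proof}
We start from $U=V$. For $d=k-1,\dots,0$ in turn, we remove finitely many subvarieties of
dimension $d$, so as to have $N_n^{1/n}\to\la$ at all remaining points of dimension $d$. This
does not affect points of larger dimension. At the generic point we have $N_n=\la^n$.

Assume that the dimensions larger than $d$ have been treated. If $d=k-1$, set $\theta=\la$, $L=1$
and $G=\{N_1=\la\}$. If $d\leq k-2$, then $\la_d<\la$ by \eqref{eq:equal} and log-concavity. In
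this case pick $\theta\in(\la_d,\la)$, let $G$ be the union of the open sets
$\{N_j\geq\theta^j\}$ for $j\geq1$, and choose $L$ so that those with $j\leq L$ cover $G$. In both
cases $G$ is open and contains all points of dimension larger than $d$. So the set $F$ of points
of dimension $d$ in $U\setminus G$ is finite. Put
$$
\mathcal B=\{\xi\in U:\ \dim\xi=d,\text{ and every descendant of $\xi$ has a descendant in }F\}.
$$
Descendants of points of $\mathcal B$ belong to $\mathcal B$.

We claim that $\mathcal B$ is finite. If not, some $\xi_0\in F$ has an infinite forward orbit
$\xi_j=f^j(\xi_0)$ consisting of pairwise distinct points of $\mathcal B$. Suppose that $\xi_j$
has a preimage in $U$ other than $\xi_{j-1}$. This preimage lies in $\mathcal B$, hence on the
forward orbit of a point of $F$, and $\xi_j$ is the first point where that orbit joins the
sequence $(\xi_i)$. This can happen for at most $\#F$ values of $j$. So there is $j_0$ such that,
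for $j>j_0$, the point $\xi_j$ lies in $G$ and has $\xi_{j-1}$ as its only preimage in $U$.

If $d=k-1$, this says that $[\xi_{j-1}:\xi_j]=\la$ for $j>j_0$. Then the closure of $\xi_{j_0}$
is a wandering hypersurface, which is excluded. If $d\leq k-2$, then for each $j\geq j_0+L$ there
is $i\in\{1,\dots,L\}$ with $[\xi_{j-i}:\xi_j]=N_i(\xi_j)\geq\theta^i$. Hence
$[\xi_{j_0}:\xi_j]\geq\theta^{j-j_0-L}$, which contradicts \eqref{eq:bezout} because
$\theta>\la_d$. The claim follows.

We now remove the closures of the points of $\mathcal B$. Any remaining point $\xi$ of dimension
$d$ had a descendant $\zeta$ with no descendant in $F$. Neither the backward orbit from $\xi$ to
$\zeta$ nor the descendants of $\zeta$ meet $\mathcal B$, so they are all still present. If
$d=k-1$, this gives (2), and hence $N_n(\xi)^{1/n}\to\la$. If $d\leq k-2$, Lemma \ref{lem:greedy}
gives $\liminf N_n(\xi)^{1/n}\geq\theta$, both before and after the removal. On the other hand,
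a point of $\mathcal B$ has finitely many descendants, so it satisfies
$\limsup N_n^{1/n}\leq\la_d$ by \eqref{eq:bezout}. Thus $\mathcal B$ does not depend on $\theta$,
and we may let $\theta$ tend to $\la$.

When all dimensions have been treated, the open sets $\{N_j\geq\theta^j\}$, $j\geq1$, cover $U$
for each $\theta<\la$. Finitely many suffice, and Lemma \ref{lem:greedy} gives (1).
\end{proof}

In the rest of this section and in the next one, $f$ has no wandering hypersurface and $U$ is
the open set just constructed.

\subsection{Depth}\label{subs:depth}
Embed $X$ by $H$, and choose forms $s_i$ of the same degree $e$ whose common zero set in $X$ is
$X\setminus U$. The depth is
$$
\delta(x)=-\log\frac{\max_i|s_i(x)|}{\|x\|^e},
$$
where $\|x\|$ is the largest absolute value of the homogeneous coordinates. It is finite and
nonnegative on $U(K)$, for any valued field $K$. With the usual absolute value, the same formula
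defines a continuous exhaustion function on $U(\C)$.

Choose generators $w_j$ of the algebra $\mathcal O(V')$, and nonzero $h_i\in\mathcal O(V')$ whose
common zero set is $V'\setminus U$. For a $K$-point $z$ of $U\cap V'$, set
$$
\sigma(z)=\log^+\max_j|w_j(z)|+\log^+\min_i|h_i(z)|^{-1}.
$$
There is a constant $C_0\geq1$, independent of $K$, such that
\begin{equation}\label{eq:size}
\delta(z)\leq C_0\,\sigma(z)\quad\text{and}\quad\sigma(z)\leq C_0\max\{\delta(z),\delta(f(z))\}.
\end{equation}
To see this, cover a variety by finitely many affine charts. Define the \emph{size} of a
$K$-point as the minimum, over the charts containing it, of $\log^+$ of its largest coordinate.
Suppose that an affine chart is covered by principal open sets $\{g_l\neq0\}$. A relation
$\sum a_lg_l=1$ then shows that, at each point, some $\log|g_l|^{-1}$ is at most a constant times
the size. It follows that morphisms increase size by at most a constant factor. So size is well
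defined up to such factors, and closed embeddings preserve it. Now $\delta$ is a size on $U$, and
$\sigma$ is comparable to a size on $U\cap V'$. We obtain \eqref{eq:size} from the inclusions
$U\cap V'\subset U\subset V$ and the closed embedding $z\mapsto(z,f(z))$ of $U\cap V'$ in
$U\times V$.

\subsection{Limits}
Fix a non-principal ultrafilter on $\N$, along which all limits in this subsection are taken.
Let $(K_n,|\cdot|_n)$ be either a sequence of valued fields, or the sequence
$(\C,|\cdot|^{1/n})$. Consider the sequences $(a_n)$ with $\lim|a_n|_n<\infty$, modulo those with
$\lim|a_n|_n=0$. They form a field, on which $\lim|a_n|_n$ is a non-Archimedean absolute value
that is trivial on $\C$. Let $K$ be its completed algebraic closure. Using homogeneous
coordinates of norm one, any sequence $x_n\in X(K_n)$ defines a limit $x\in X(K)$, and
$\delta(x)=\lim\delta(x_n)$.

\begin{lem}\label{lem:limit}
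If $\lim\delta(x_n)<\infty$, then $x\in U(K)$, and each backward orbit of $x$ in $U(K)$ is a limit
of backward orbits of the $x_n$ in $U(K_n)$.
\end{lem}

\begin{proof}
It is enough to treat orbits of length one. The $w_j$ are integral over $\mathcal O(V)$, so the
$\la$ preimages of $x_n$, numbered arbitrarily, have limits in $V'(K)$. These limits are
distinct, because the complement of the diagonal in $V'\times_VV'$ is also finite over $V$. So
they are all the preimages of $x$. If one of them lies in $U$, then so do its approximants, for
$n$ in a set of the ultrafilter.
\end{proof}

The next statement is the only place where the absence of traps is used.

\begin{pro}\label{pro:control}
Assume that $U$ contains no trap. There is $L_0$ such that, for every valued field $K$, every
$x\in U(K)$ has a backward orbit in $U(K)$ of length at most $L_0$ whose last point has depth at
most $\delta(x)/2$.
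\end{pro}

\begin{proof}
Otherwise there is a counterexample $x_n\in U(K_n)$ for each $L_0=n$. Its depth is positive.
Raising the absolute value to a power, we may assume that $\delta(x_n)=1$. By Lemma
\ref{lem:limit}, all backward orbits of the limit point have depth at least $1/2$. By
Proposition \ref{pro:open}, this point is a trap.
\end{proof}

\section{Compact invariant sets of large entropy}\label{sec:entropy}

\subsection{A height inequality}
Write $d_n=\deg_{k-1}(f^n)$, so that $d_n^{1/n}\to\la$.

\begin{lem}\label{lem:height}
Let $h$ be a rational function on $X$. There is a constant $C$ such that, for every $n$, one can
find a hypersurface $\Sigma\subset\P^k$ and a nonzero complex form $P_{n,h}$ of degree at most
$Cd_n$ with the following property. If $K'$ is a valued field and $y\in\P^k(K')\setminus\Sigma$
has coordinates of norm one, then
$$
\sum_{\pi\circ f^n(z)=y}\log^+|h(z)|\leq-\log|P_{n,h}(y)| .
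$$
\end{lem}

\begin{proof}
Choose $\Sigma$ so that, over its complement, $\pi\circ f^n$ is finite \'etale and $h$ is regular.
Write
$$
\prod_{\pi\circ f^n(z)=y}(Z-h(z))=\frac1{P_0(y)}\sum_{j=0}^rP_j(y)Z^{r-j},
$$
where the $P_j$ are forms of the same degree without a common factor. By Gauss's lemma,
$$
\prod_z\max(1,|h(z)|)=\max_j|P_j(y)|/|P_0(y)|\leq1/|P_0(y)|.
$$
Applied at the prime divisors of $\P^k$, Gauss's lemma also shows that the divisor of $P_0$ is
the pushforward of the polar divisor of $h$, computed on a resolution of $\pi\circ f^n$. Hence
$\deg P_0\leq C\,H\cdot(f^n)^*H^{k-1}=Cd_n$. We take $P_{n,h}=P_0$.
\end{proof}

\subsection{A gap in the depths}
We now show that there is a level of depth, not too large, that very few backward orbits reach
by a small step. The constant $A$ is that of Theorem \ref{thm:scales}.

\begin{pro}\label{pro:gap}
Fix $\e>0$ and $C_1\geq1$, and let $N$ be large enough. For every valued field $K$ and every
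$x\in U(K)$ with $\delta(x)\leq1$, there is $M\in[C_1,e^{3(A+1)\e N}]$ with the following
property. For $1\leq n\leq N$, at most $e^{-\e N}\la^n$ backward orbits $x=x_0,\dots,x_n$ in
$U(K)$ satisfy
\begin{equation}\label{eq:gap}
\max_j\delta(x_j)\leq M\quad\text{and}\quad\delta(x_n)>M/C_1 .
\end{equation}
\end{pro}

\begin{proof}
We may enlarge $K$ so that $|K^*|=\R_{>0}$. The letter $C$ will denote constants independent of
$N$, $K$ and $x$. Set $\eta=e^{-3\e N}$. For $N$ large, we have $d_n\leq e^{\e N}\la^n$ for all
$n\leq N$.

\smallskip
\noindent\emph{Step 1: a disc through $x$.}
Choose a standard affine chart of $\P^k$ in which the coordinates of $y=\pi(x)$ have absolute
value at most one. Let $a$ be given by Theorem \ref{thm:scales}, and set
$$
M=a/\eta,\qquad b=a/\eta^2,\qquad\Delta=\{|t|\leq e^{-a}\}.
$$
Let $\mathcal H$ be the finite set of functions $w_j$, $h_i$ and $1/h_i$ from \S\ref{subs:depth}.
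Choose $u\in\C^k$ generic, in the sense of \S\ref{subs:gauss}, for all the $P_{n,h}$ with
$n\leq N$ and $h\in\mathcal H$. We also require that the line $t\mapsto y+tu$ lie in none of the
corresponding hypersurfaces $\Sigma$.

Since $\delta(x)\leq1$, an equation of $\P^k\setminus V_0$ has absolute value at least $e^{-C}$ at
$y$. As $a\geq1/\eta>C$, the map $t\mapsto y+tu$ sends $\Delta$ into $V_0$. In residue
characteristic zero, every finite \'etale cover of a closed disc is trivial \cite[\S6.3]{be}. So
this map lifts to an analytic map $g_0:\Delta\to V$ with $g_0(0)=x$.

We call $g_0$ the branch of order $0$. A \emph{branch of order} $n\geq1$ is an analytic map
$g:\Delta\to V'$ such that $f\circ g$ is a branch of order $n-1$. A branch with values in $V$
lifts through each of the $\la$ preimages of its value at $0$, again because covers of $\Delta$
are trivial.

\smallskip
\noindent\emph{Step 2: few branches are bad.}
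Let $|\cdot|_\Delta$ be the Gauss norm on the field of meromorphic functions on $\Delta$, and set
$M'=M/(2C_0C_1)$. We say that a branch $g$ of order $n\in\{1,\dots,N\}$ is \emph{bad} if
\begin{itemize}
\item[(a)] $\log|h\circ g|_\Delta>M'$ for some $h\in\mathcal H$, or
\item[(b)] some $h_i\circ g$ has a zero $t$ with $a\leq v(t)\leq b$.
\end{itemize}
View the branches of order $n$ as points of $X$ over the field of meromorphic functions on
$\Delta$. They are distinct preimages of $y+tu$ under $\pi\circ f^n$. So Lemma \ref{lem:height}
applies to them, for any non-Archimedean absolute value on this field that is trivial on $\C$.
With the Gauss norm and \eqref{eq:gauss}, it gives
$$
\sum_g\log^+|h\circ g|_\Delta\leq v_a(P_{n,h})\leq Cad_n .
$$
Hence at most $Cad_n/M'\leq C\eta d_n$ branches satisfy (a). With the order of vanishing at a
point $t_0\in\Delta$, and $h=1/h_i$, it gives
$$
\sum_g{\rm ord}_{t_0}(h_i\circ g)\leq{\rm ord}_{t_0}P_{n,h}(y+tu).
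$$
Summing over $t_0$ and using the choice of $a$, we find that at most $C\eta d_n$ branches
satisfy (b).

\smallskip
\noindent\emph{Step 3: an orbit satisfying \eqref{eq:gap} meets a bad branch.}
Take such an orbit. Suppose that $x_{j-1}=g_{j-1}(0)$ for a branch $g_{j-1}$ with values in $V$.
Let $g_j$ be its lift through $x_j$, and assume that $g_j$ is not bad. By \eqref{eq:size} there is
$i$ with $|h_i(x_j)|\geq e^{-C_0M}$. If $h_i\circ g_j$ vanished at some $t\in\Delta$, the Schwarz
lemma would give
$$
e^{-C_0M}\leq|h_i(x_j)|\leq|h_i\circ g_j|_\Delta\,e^a|t|\leq e^{M+a}|t| .
$$
Then $a\leq v(t)\leq(C_0+2)M\leq b$, and $g_j$ would satisfy (b). So $h_i\circ g_j$ has no zero.
This has two consequences. First, $g_j$ takes its values in $U\subset V$, so the construction can
be continued. Second, $|h_i\circ g_j|$ is constant on $\Delta$. Since (a) fails, we get
$\sigma(x_j)\leq2M'$, and therefore $\delta(x_j)\leq M/C_1$.

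This conclusion is false for $j=n$. So there is $j\leq n$ such that $x_j$ is the value at $0$ of a
bad branch of order $j$. By Step 2, the number of orbits satisfying \eqref{eq:gap} is at most
$$
\sum_{j=1}^nC\eta d_j\la^{n-j}\leq CNe^{-2\e N}\la^n\leq e^{-\e N}\la^n .\qedhere
$$
\end{proof}

\begin{cor}\label{cor:drift}
For every $\e>0$ there are arbitrarily large $N$ with the following property. Every point of
$U(K)$ of depth at most $1$ has at least $e^{-\e N}\la^N$ backward orbits of length $N$ in $U(K)$
along which the depth is at most $e^{3(A+1)\e N}$.
\end{cor}

\begin{proof}
By Proposition \ref{pro:open} there are integers $\ell\geq1$ and $r\geq(\la e^{-\e/2})^\ell$ such
that $N_\ell\geq r$ on $U$. We claim that there is $C_1\geq1$ such that, for all $K$ and $R>0$,
every point of depth at most $R$ has $r$ backward orbits of length $\ell$ along which the depth is
at most $C_1R$. Otherwise, take counterexamples with $C_1=n$, normalized so that $R=1$. Their
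limit has $r$ backward orbits of length $\ell$ in $U$, and Lemma \ref{lem:limit} gives a
contradiction.

Apply Proposition \ref{pro:gap} with this $C_1$ and with $N=q\ell$. Let $\nu_i$ be the number of
backward orbits of length $i\ell$ that have depth at most $M$ throughout and at most $M/C_1$ at
the end. Then $\nu_0=1$. Each of these orbits has $r$ continuations of length $\ell$ with depth at
most $M$, so
$$
\nu_{i+1}\geq r\nu_i-e^{-\e N}\la^{(i+1)\ell}\qquad(0\leq i<q).
$$
It follows that $\nu_q/r^q\geq1-qe^{-\e N/2}$. Hence $\nu_q\geq r^q/2\geq e^{-\e N}\la^N$ for
large $q$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:main}}
We construct $V$ and $U$ inside the given Zariski open set. The argument uses only the fact that
this particular $U$ contains no trap. Let $L_0$ be given by Proposition \ref{pro:control}. It is
important that $L_0$ does not depend on $\e$.

Fix $\e\in(0,\log\la)$, take $N\geq2/\e$ as in Corollary \ref{cor:drift}, and set
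$$
N'=\big\lfloor\big(1+(5A+6)L_0\,\e\big)N\big\rfloor .
$$
Let $x\in U(K)$ have depth at most $1$. We continue each orbit given by Corollary \ref{cor:drift}
by applying Proposition \ref{pro:control} at most $(5A+6)\e N$ times, until the depth is at most
$1/2$. The resulting backward orbits have lengths between $N$ and $N'$.

We now return to complex points and the usual absolute value. We claim that there is an integer
$R\geq1$ such that every $z\in U(\C)$ with $\delta(z)\leq R$ has at least $e^{-\e N}\la^N$
backward orbits which
\begin{itemize}
\item[-] have lengths between $N$ and $N'$, and differ pairwise within the first $N$ steps;
\item[-] stay in $\{\delta\leq R^2\}$ and end in $\{\delta\leq R\}$.
\end{itemize}
If not, let $z_n$ be a counterexample for $R=n$, and pass to the limit using $(\C,|\cdot|^{1/n})$.
The limit point has depth at most $1$. By Lemma \ref{lem:limit}, the finitely many orbits just
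constructed for it are limits of backward orbits of the $z_n$. Along these orbits $\delta/n$ has
finite limits, and at their last points the limit is at most $1/2$. This contradicts the choice
of $z_n$, and proves the claim.

Let $Z=\{z\in U(\C)\cap V':\ \delta(z)\leq R^2,\ \delta(f(z))\leq R^2\}$. Since $f:V'\to V$ is a
finite covering, $Z$ is compact, and there is $\rho>0$ such that two distinct points of $Z$ with
the same image are at distance at least $\rho$. We may take $R$ so large that
$\{\delta\leq R\}$ is nonempty. Start from one of its points and concatenate the orbits given by
the claim. For every $q$, we obtain at least $(e^{-\e N}\la^N)^q$ distinct backward orbits of
length $qN'$. Read forwards, they give orbit segments in $Z$, and these are $\rho$-separated.

Misiurewicz's proof of the variational principle \cite[Theorem 8.6]{wa}, applied to these
segments, gives an invariant probability measure on $Z$ with entropy at least
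$$
\frac N{N'}(\log\la-\e)\geq\frac{\log\la-\e}{1+(5A+6)L_0\,\e}.
$$
Its support is a compact invariant subset of $U$. The right side tends to $\log\la$ as
$\e\to0$, which proves the first assertion.

Given another model, we apply this to an open set on which the two models are isomorphic and $f$
is holomorphic in both. Together with \eqref{eq:upper}, this gives the second assertion. \qed

\section{The case of surfaces}\label{sec:surfaces}

In this section $k=2$ and $\la_1=\la_2=\la>1$.

\subsection{Wandering curves}

\begin{pro}\label{pro:wander}
If $f$ has a wandering curve, then it preserves a fibration and acts on the base with degree one.
\end{pro}

\begin{proof}
Boucksom, Favre and Jonsson \cite{bfj} proved that $\deg_1(f^n)=O(\la_1^n)$ whenever
$\la_1^2>\la_2$. By \eqref{eq:bezout}, the curves $W_n=f^n(W)$ therefore have bounded degree.
Consider the Zariski closure of $\{W_n\}$ in the Chow variety, and let $B$ be the union of its
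components of positive dimension. For each $j$, the condition that a curve be irreducible, and
that $f^j$ have degree $\la^j$ on it, is constructible. It holds for all $W_n$. So a very general
member $\Gamma$ of any component of $B$ satisfies it for all $j$.

If $z$ is a very general point of such a $\Gamma$, then $\Gamma$ contains all the $\la^j$ points
of $f^{-j}(f^j(z))$, for every $j$. Two distinct irreducible curves have finite intersection, so
exactly one member of $B$ passes through a very general point of $X$. Thus the members of $B$ are
the fibers of a fibration. The map $f$ sends infinitely many fibers to fibers, so it preserves
this fibration. It has degree $\la$ on the fibers, hence degree one on the base.
\end{proof}

\subsection{Traps}
Let $U$ be as in Proposition \ref{pro:open}, and let $D=X\setminus U$. The \emph{center} of
$z\in X(K)$ is the scheme point of $X$ given by reduction modulo the maximal ideal of the
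valuation ring. It lies in $D$ exactly when $\delta(z)>0$.

\begin{pro}\label{pro:trap}
Assume that $f$ has no periodic point of indeterminacy and that $U$ contains a trap. Then there
is an irreducible curve $E$, of some period $m$, on which $f^m$ has degree $\la^m$.
\end{pro}

\begin{proof}
Let $x$ be the trap. It has positive depth, so it is not a point of $U(\C)$. By Proposition
\ref{pro:open}(2), we may replace $x$ by a descendant and assume that all its iterated preimages
lie in $U(K)$. They all have depth at least some $c>0$.

\smallskip
\noindent\emph{Step 1: the closure of the centers.}
Along a backward orbit, consecutive reductions are related by the closure of the graph of $f$.
So each point of $I$ occurs at most once as a center. Choose a backward orbit with the largest
possible number of centers in $I$, and replace $x$ by a preimage of its last point. Now no
descendant of $x$ is centered in $I$.

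Let $Y\subset D$ be the Zariski closure of the centers of the descendants of $x$. By
Noetherianity, we may assume that $Y$ does not change when $x$ is replaced by a descendant. Then
$f(Y\setminus I)$ is a dense subset of $Y$. So $f$ permutes the irreducible components of $Y$,
and contracts no curve among them.

\smallskip
\noindent\emph{Step 2: the case where $Y$ contains a curve.}
For a curve component $E$ of $Y$, let $\kappa(E)\geq1$ be the multiplicity of $E$ in the pullback
of $f(E)$. Choose a finite set $S\subset Y$ containing $I\cap Y$ and the isolated and singular
points of $Y$. We take it so large that the following hold at every point of $E\setminus S$,
where $t$ is a local equation of $E$:
\begin{itemize}
\item[-] the depth of a $K$-point $z$ centered there is $v(t(z))$ times a constant depending on $E$;
\item[-] a local equation of $f(E)$ pulls back to a unit times $t^{\kappa(E)}$;
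\item[-] $f$ is \'etale if $\kappa(E)=1$.
\end{itemize}

Some descendant has a center that is not a periodic closed point, for otherwise all centers would
lie in a single cycle and $Y$ would be finite. Along an infinite backward orbit of this
descendant, the centers are either generic points of curves or pairwise distinct closed points.
So they eventually avoid $S$, and then follow one cycle of curves. From then on, $v(t)$ is
divided by $\kappa$ at each step. The depth does not tend to zero, so $\kappa=1$ on every curve
of this cycle.

Let $E$ be one of these curves, and let $m$ be its period. The centers are dense in $E$, so some
descendant $z$ is centered on $E$ outside the images of $S$ under $f^0,\dots,f^m$. All the
$\la^m$ preimages of $z$ under $f^m$ are centered on $E$, at points where $f^m$ is \'etale. Their
reductions are therefore distinct. Hence $f^m|_E$ has degree $\la^m$.

\smallskip
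\noindent\emph{Step 3: the case where $Y$ is finite.}
Then $Y$ is a cycle of closed points outside $I$. For a descendant $z$, let $\mu(z)$ be the
smallest valuation at $z$ of a function in the maximal ideal of its center. Since $f$ is
holomorphic near $Y$, the function $\mu$ does not increase along backward orbits. We claim that
$\inf\mu=0$.

Let $g$ be the first return map at $p\in Y$. A descendant centered at $p$ has at least two
preimages under $g$, all centered at $p$. So $Dg(p)$ is not invertible. If $Dg(p)$ is nilpotent,
then taking a preimage under $g^2$ divides $\mu$ by at least $2$, and the claim follows.

Otherwise $Dg(p)$ has eigenvalues $\alpha\neq0$ and $0$. Solving term by term, we find a formal
invariant curve tangent to the first eigenspace. So there are formal coordinates $(y,u)$ with
$$
y\circ g=\alpha y+\text{higher order terms},\qquad u\circ g=u\cdot w,\qquad w(0,0)=0 .
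$$
Formal series with complex coefficients converge at all $K$-points centered at $p$. As $g$ is
injective on $\{u=0\}$, some descendant $z$ has $u(z)\neq0$. Any preimage $z'$ of $z$ under $g$
satisfies $v(u(z'))\leq v(u(z))-\mu(z')$. Hence $\mu$ is summable along every backward $g$-orbit
of $z$, which proves the claim.

Choose a descendant with $\mu\leq1/n$. Among its descendants, choose one, $z_n$, whose depth is at
most twice the infimum. Then $\mu(z_n)/\delta(z_n)\leq1/(cn)$, and all descendants of $z_n$ have
depth at least $\delta(z_n)/2$. Normalize the absolute values so that $\delta(z_n)=1$, and let
$z_\infty$ be the limit. By Lemma \ref{lem:limit}, all its descendants have depth at least $1/2$.

The center of $z_\infty$ lies in $D$ and specializes to a point of $Y$. It is not that point,
because $\mu(z_n)\to0$ after normalization. So it is the generic point of a curve in $D$. In
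particular $z_\infty$ lies over the generic point of $X$, and all its iterated preimages lie in
$U$. Their centers also lie in $D$ and specialize to points of $Y$. None of them is a point of
$Y$, since otherwise $z_\infty$ would be centered in $Y$. So they are all generic points of
curves, and Steps 1 and 2 apply to $z_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:surface}]
By Proposition \ref{pro:wander} there is no wandering curve. If the conclusion of Theorem
\ref{theo:main} fails, then its proof shows that some open set given by Proposition
\ref{pro:open} contains a trap. Proposition \ref{pro:trap} then provides the curve $E$. The map
$f^m$ induces a holomorphic map of degree $\la^m$ on the normalization of $E$. This map has a
non-atomic invariant measure of entropy $m\log\la$. Only countably many points of $E$ have an
orbit that meets $I$, so $\htop(f)\geq\log\la$. We conclude with \eqref{eq:upper}.
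\end{proof}

\section{Examples}\label{sec:examples}

\subsection{The two obstructions}\label{subs:obstructions}

\begin{exa}
Let $E$ be an elliptic curve, let $\tau\in E$ generate a dense subgroup, and let
$f(z,w)=(z^d,w+\tau)$ on $\P^1\times E$, with $d\geq2$. The fibers $\P^1\times\{w\}$ are
wandering curves. The complement of one fiber contains no nonempty compact invariant set.
\end{exa}

\begin{exa}
Let $f(z,w)=(z^2,w+z+2)$ and $U=\C^*\times\C$. Any $K$-point with $|z|=1<|w|$ is a trap. A
compact invariant subset of $U$ would lie in $\{|z|=1\}$, where ${\rm Re}\,w$ increases by at
least $1$ at each step. So it must be empty.
\end{exa}

\subsection{The maps of Kaschner, P\'erez and Roeder}
These are
\begin{align*}
\varphi[x:y:z]&=[-y^2:x(x-z):-(x+z)(x-z)],\\
\psi[x:y:z]&=[x(x-y)+2z^2:(x+y)(x-y)+z^2:z^2].
\end{align*}
It is proved in \cite{kpr} that both have $\la_1=\la_2=2$ and preserve no foliation, hence no
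fibration. Each has a single point of indeterminacy $p$, which is blown up to a line $\Gamma$. By
Theorem \ref{theo:surface}, it suffices to check that no forward orbit starting on $\Gamma$
reaches $p$.

For $\varphi$ we have $p=[1:0:1]$ and $\Gamma=\{z=-2y\}$. On $\{xy=0\}$ the map acts by
$$
[0:1:t]\mapsto[1:0:-t^2]\mapsto[0:1:t^2-1].
$$
So for real $t$ the orbit of $[0:1:t]$ never reaches $p$. This applies to $[0:1:-2]$ and to
$[1:0:0]=\varphi[0:1:0]$, which are the two points of $\Gamma\cap\{xy=0\}$. Any other orbit can
enter $\{xy=0\}$ only through the line $\{x=z\}$, and this line is contracted to $[1:0:0]$.
Hence $p$ is not periodic.

For $\psi$ we have $p=[1:1:0]$ and $\Gamma=\{2x-y=3z\}$. The affine plane $\{z\neq0\}$ is
invariant, and $\Gamma$ meets the line at infinity at $[1:2:0]$. On that line $\psi$ acts by
$[1:t:0]\mapsto[1:t+1:0]$. So again $p$ is not periodic. This proves the first part of Theorem
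\ref{theo:examples}.

\subsection{Linear perturbations}
Let $f$ be as in the second part of Theorem \ref{theo:examples}. By \cite[Theorem B]{dlr}, for
$T$ outside a countable union of proper algebraic subsets, the map $T\circ f$ has
$\la_1=\la_2=d$ and no invariant foliation. For each $m$, consider the set of $T$ for which
$T\circ f$ has a cycle of length $m$ through $I$, in the sense of the introduction. It is Zariski
closed, being the projection of a closed subset of ${\rm Aut}(\P^2)\times(\P^2)^m$.

To see that it is a proper subset, we use the construction of \cite{dlr}. Choose a line $\Gamma$
disjoint from $I$, and a point $p_0$ outside $\Gamma\cup f(\Gamma)\cup f(I)$, where $f(I)$ is the
total transform. Let $\Omega$ be a small neighborhood of $\Gamma$, disjoint from $I$. If $T$ is
close enough to the linear projection from $p_0$ onto $\Gamma$, then $T\circ f$ sends both $I$
and $\Omega$ into $\Omega$. So it has no periodic point of indeterminacy. Theorem
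\ref{theo:surface} therefore applies to $T\circ f$ for very general $T$, which completes the
proof of Theorem \ref{theo:examples}. \qed

\end{document}
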